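# Tensor saturation for $E_6$, and Hecke versus tensor nonvanishing in simply laced type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kapovich–Millson saturation conjecture for $E_6$ and deduce that $F_4$ has saturation factor $2$. We also prove that, in every simply laced type, a structure constant of the spherical Hecke algebra is nonzero exactly when the corresponding tensor product multiplicity is nonzero. For every simple group, we reduce the Kapovich–Millson saturation factor $k_R^2$ to $k_R$.

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra with root lattice $Q$. For a tuple $\lambda=(\lambda_1,\dots,\lambda_n)$ of dominant weights, put
$$A_\lambda=(V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n})^{\mathfrak g},\qquad \Sigma\lambda=\lambda_1+\dots+\lambda_n .$$
Call $\lambda$ *feasible* if $A_{N\lambda}\ne0$ for some $N\ge1$. An integer $k\geq 1$ is a *saturation factor* if $A_{k\lambda}\neq0$ for every feasible triple with $\Sigma\lambda\in Q$.

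Kapovich and Millson conjectured that $1$ is a saturation factor in simply laced type, and asked whether $2$ is one in all other types [KM1; KM2, Question 1.3]. The Newell–Littlewood saturation conjecture of Gao, Orelowitz and Yong [GOY, Conjecture 5.5] is a stable-range version of this problem for the classical groups. It was proved by Min [M]. For the general problem, the best results we know of are as follows.

| Type | Known factor | Source |
|---|---|---|
| $A_n$ | 1 | Knutson–Tao [KT] |
| $D_4$; $D_5,D_6$ | 1 | Kapovich–Kumar–Millson [KKM]; Kiers [Ki1] |
| all $D_n$ | 1 | OpenAI, September 2026 preprint [O] |
| $C_n$; $B_n$; $G_2$ | 2 | [BK]; [HS]; [KM1] |
| $E_6,\ E_7,\ E_8,\ F_4$ | 36, 144, 3600, 144 | Kapovich–Millson [KM2] |

The numbers in the last row are $k_R^2$, where $k_R$ is the least common multiple of the coefficients of the highest root.

**Theorem A.** *The saturation conjecture holds for $E_6$: if $\lambda$ is a feasible triple and $\Sigma\lambda\in Q$, then $A_\lambda\ne0$.*

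**Corollary.** *$F_4$ has saturation factor $2$.*

*Proof.* Identify weights of $F_4$ with weights of $E_6$ fixed by the diagram automorphism. These lie in the root lattice of $E_6$. Hong and Shen [HS, Proposition 1.4] show that $\dim A_\lambda^{F_4}\le\dim A_\lambda^{E_6}$, and that $A^{E_6}_\lambda\neq0$ implies $A^{F_4}_{2\lambda}\ne0$. Apply Theorem A between these two statements. ∎

The proof of Theorem A rests on two general results. Let $G$ be the adjoint group of $\mathfrak g$. In simply laced type, identify weights with coweights by the form with $(\alpha,\alpha)=2$ on roots. Let $c_\nu$ be the double coset basis of the spherical Hecke algebra of $G(\mathbb F_q((t)))$. Let $m_\lambda(q)$ be the coefficient of $c_0$ in $c_{\lambda_1}*\dots*c_{\lambda_n}$. It is a polynomial in $q$.

**Theorem B.** *Let $\mathfrak g$ be simply laced. For every tuple $\lambda$ and every prime power $q$, we have $m_\lambda(q)\neq0$ if and only if $A_\lambda\ne0$.*

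The "if" direction is known in all types [KLM; H]. For type $E$, the converse was known for triples after dilation by $k_R$, or when one weight is a sum of minuscule weights. The converse is false for $B_2$ and $G_2$ [KM2].

**Theorem C.** *Let $\mathfrak g$ be any simple Lie algebra, and let $\lambda$ be a feasible triple with $\Sigma\lambda\in Q$. Then $A_{k\lambda}\neq0$ for some $k$ dividing a coefficient of the highest root. In particular, $k_R$ is a saturation factor.*

Together with the results in the table, this answers the question of Kapovich and Millson for every simple group except $E_7$ and $E_8$. **We do not prove saturation for those two groups.** For them, Theorem C gives some $k\le4$ and some $k\le6$ respectively, hence factors $12$ and $60$.

The proof of Theorem A goes as follows.

1. An extremal vertex argument shows that a counterexample must come from a subgroup of type $3A_2$ or $A_1+A_5$.
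2. The proof of Theorem B shows that $A_\lambda=0$ forces a family of $G$-bundles on $\mathbb P^1$ into the theta divisor.
3. This produces a pencil of differential equations whose solutions are polynomial in the parameter.
4. A scaling argument and a count of osculating flags show that no such pencil arises from these two subgroups.

For Levi subgroups of $E_6$ we use the known saturation theorems in types $A$, $D_4$ and $D_5$.

## 2. Notation

Fix $T\subset B\subset G$, with Weyl group $W$. Let $P_j$ be the stabilizer of the highest weight line of $V_{\lambda_j}$. Put $X=X_\lambda=\prod_jG/P_j$, with the ample line bundle $\mathcal L$ for which $H^0(X,\mathcal L^m)^{\mathfrak g}=A_{m\lambda}^*$. If $\Sigma\lambda\in Q$, then $\mathcal L$ is $G$-linearized. The $T$-fixed points of $X$ are the tuples $\mu$ with $\mu_j\in W\lambda_j$, and $\mathcal L_\mu$ has weight $-\Sigma\mu$.

Let $H\supset T$ be a connected reductive subgroup, with root lattice $Q_H$. Put $X^H_\mu=\prod_jH\mu_j\subset X$. Let $A^H_\mu$ be the space of invariants in the tensor product of the irreducible $\mathfrak h$-modules with extremal weights $\mu_j$. Call $\mu$ *$H$-feasible* if some $A^H_{N\mu}\ne0$, that is, if $X^H_\mu$ has an $H$-semistable point.

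## 3. An extremal vertex

The idea of looking for an invariant at an extremal vertex goes back to [KT].

**Proposition 3.1.** *Let $\lambda$ be a feasible triple with $\Sigma\lambda\in Q$. There are $\tau\in T$ and a $T$-fixed point $\mu\in X$ such that $\mu$ is $Z_G(\tau)^\circ$-feasible, $(\Sigma\mu)(\tau)$ has finite order $k$, and $A_{k\lambda}\neq0$.*

*Proof.* Let $\mathcal R=\bigoplus_mH^0(X,\mathcal L^m)^G$. We use the following known description. Fixing two opposite flags identifies each $\mathcal R_m$, compatibly with products, with a space of functions on a maximal unipotent subgroup. This space is spanned by dual canonical basis elements. Their string parameters are exactly the lattice points of $m\Pi$, for a rational polytope $\Pi$ [BZ, Theorem 2.3 and its proof]. The string parametrization is a lexicographic highest-term valuation $\nu$ [BZ; Ka]. Thus $\nu(fg)=\nu(f)+\nu(g)$, and $\nu(\mathcal R_m\setminus0)$ is the set of lattice points of $m\Pi$.

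Let $v$ be the lexicographically largest point of $\Pi$. It is a vertex, hence rational. Let $k$ be its denominator, so that $\mathcal R_k\neq0$. The spaces
$$I_m=\{0\}\cup\{f\in\mathcal R_m\setminus 0:\nu(f)<mv\}$$
form a homogeneous prime ideal $I$. The quotient $(\mathcal R/I)_m$ has dimension one if $k\mid m$, and is zero otherwise. So $I$ is a closed point of $X/\!/G$. Choose $x$ in the closed semistable orbit above it. Then some element of $\mathcal R_m$ is nonzero at $x$ if and only if $k\mid m$.

Let $k'$ be the order of the character by which the stabilizer $G_x$ acts on $\mathcal L_x$. Clearly $k'\mid k$. Conversely, take $f\in\mathcal R_k$ with $f(x)\neq0$. The bundle $\mathcal L^{k'}$ has a nonzero invariant section on $Gx$, which is closed in the affine variety $\{f\ne0\}$. Extend this section invariantly and multiply by a power of $f$. The result is an element of some $\mathcal R_{k'+lk}$ that is nonzero at $x$. Hence $k=k'$.

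Choose a semisimple $\tau\in G_x$ acting on $\mathcal L_x$ with order $k$. After conjugation, $\tau\in T$. Put $H=Z_G(\tau)^\circ$. The component of $X^\tau$ through $x$ has the form $X^H_\mu$. Restricting $f$ shows that $\mu$ is $H$-feasible. Finally, $\tau$ acts on $\mathcal L_x$ and on $\mathcal L_\mu$ by the same scalar. ∎

*Proof of Theorem C.* Feasibility gives $\Sigma\mu\in Q\cap\mathbb QQ_H$, and $Q_H$ is trivial on $\tau$. So $k$ divides the order of the torsion subgroup of $Q/Q_H$. The root system of $H$ has a base conjugate to a proper subset of the extended Dynkin diagram. The torsion subgroup is therefore cyclic, and its order is the greatest common divisor of the marks of the omitted nodes. ∎

In type $A$, this is a new proof of the Knutson–Tao theorem.

## 4. Bundles on the projective line

From now on $\mathfrak g$ is simply laced, with highest root $\theta$ and Coxeter number $h$. We regard $G$ as a matrix group through the adjoint representation. Fix distinct points $z_1,\dots,z_n\in\mathbb C$, called *marked*, and write $t=z-z_j$ near $z_j$.

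Let $\mathrm{Gr}^\nu=G[[t]]\,t^{-\nu}$ in the affine Grassmannian. A point of $\prod_j\mathrm{Gr}^{\lambda_j}$ defines a $G$-bundle $E$ on $\mathbb P^1$ by modifying the trivial bundle at the marked points. Write $\mathcal E$ for its adjoint bundle.

The fixed locus of loop rotation is $\prod_jG\,t^{-\lambda_j}=X$. A point $x\in X$ gives a decreasing filtration of $\mathfrak g$ at each $z_j$. The local sections of $\mathcal E_x$ there are the series
$$\sum_m a_mt^m,\qquad a_m\in\mathfrak g^{\ge-m}.\tag{1}$$

We recall some standard facts [R]. Every $G$-bundle on $\mathbb P^1$ is induced from $\mathcal O(1)$ by a cocharacter $\kappa$, and we denote it $\mathcal O(\kappa)$. For our bundles, $\kappa\equiv\Sigma\lambda\pmod Q$. Let $\mathrm{Bun}$ be the moduli stack. In its component with $\kappa\in Q$, the nontrivial bundles form an irreducible divisor $\Theta$. The open stratum of $\Theta$ consists of the bundle $\mathcal O(\theta)$, which has $h^1(\mathcal E)=1$.

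Theorem B is part of the following statement.

**Theorem 4.1.** *The following are equivalent:*

1. $A_\lambda\ne0$;
2. $m_\lambda(q)\neq0$;
3. $E_x$ *is trivial for some* $x\in X$.

The implication (1)⇒(2) is [H, Theorem 1.1]; see also [KLM]. Each of the three conditions implies $\Sigma\lambda\in Q$.

### 4.1. Proof of (3)⇒(1)

The line bundle $\mathcal D=\det R\Gamma(\mathcal E(-1))^{-1}$ has a canonical section $D$, which vanishes exactly at nontrivial bundles.

Its divisor is $2h\Theta$. Indeed, a transversal to $\Theta$ at $\mathcal O(\theta)$ is induced, through the $SL_2$ of $\theta$, from the universal extension $0\to\mathcal O(-1)\to\mathcal F\to\mathcal O(1)\to0$. Along it, $\mathcal E$ is the sum of $\mathrm{Sym}^2\mathcal F$, of $2h-4$ copies of $\mathcal F$, and of a trivial bundle. The first summand contributes vanishing order $4$, and each copy of $\mathcal F$ contributes $1$.

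At $\mu\in X$, the weight of $\mathcal D$ is $-\sum_\alpha(\alpha,\Sigma\mu)\alpha=-2h\,\Sigma\mu$. So $\mathcal D|_X\cong\mathcal L^{2h}$. If some $E_x$ is trivial, then $\Theta$ pulls back to an effective $G$-stable divisor on $X$. Its class is $\mathcal L$, since $\operatorname{Pic}X$ is torsion-free. Its equation is a nonzero invariant section. ∎

### 4.2. An acyclicity lemma

Let $G_1=\ker(G[[t]]\to G)$ and $C_j=G_1t^{-\lambda_j}$. This is an Iwahori orbit. Put
$$Z=\prod_j\,(G\times_BC_j).$$
It is a bundle over $\prod_j\mathrm{Gr}^{\lambda_j}$ with fibre $\prod_jP_j/B$. Let $\Theta_Z\subset Z$ be the locus of nontrivial bundles.

**Lemma 4.2.** *If no $E_x$ with $x\in X_\lambda$ is trivial, then $H^*(Z,\Theta_Z;\mathbb Q)=0$.*

*Proof.* We may assume $\Sigma\lambda\in Q$, since otherwise $\Theta_Z=Z$. By the Chevalley involution, the hypothesis also holds for the dual tuple $\lambda^*$.

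On $Z$, the bundle $\mathcal D$ is $G_1^n$-equivariantly the pullback of a line bundle on $(G/B)^n$. Choose a Hermitian metric on the latter, and put $\rho=\|D\|$.

*Step 1: $\rho$ has no critical point on $Z\setminus\Theta_Z$.* At a point of this set, the modification is represented at every $z_j$ by one regular map $Y:\mathbb P^1\setminus\{z_1,\dots,z_n\}\to G$. For $\eta\in\bigoplus_jt\,\mathfrak g[[t]]$, we have
$$d\log D(\eta)=-\sum_j\operatorname{Res}_{z_j}\operatorname{tr}(\eta_j\,dY\,Y^{-1}).\tag{2}$$

This is the usual variation formula for a tau function; compare [SW, §3]. To derive it, write $\bigoplus_j\mathfrak g((t))=\mathcal H_+\oplus\mathcal H_-$. Here $\mathcal H_+=\bigoplus_j\mathfrak g[[t]]$, and $\mathcal H_-$ consists of the rational functions that are regular off the marked points and vanish at $\infty$. Then $D$ is the determinant of the projection $\pi_+:Y\mathcal H_+\to\mathcal H_+$. The space $Y\mathcal H_+$ is the graph of the finite-rank operator $a=-Y\pi_-Y^{-1}$. Its kernel for the residue pairing is
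$$-\frac{Y(z)Y(w)^{-1}-1}{z-w}.$$
Acting by $g\in G_1^n$ multiplies $D$ by $\det(1+g^{-1}\pi_+ga)$. The derivative is $\operatorname{tr}(\pi_+\eta a)$, and restricting the kernel to the diagonal gives (2).

At a critical point, (2) shows that $dY\,Y^{-1}$ has at most simple poles. Then $y=Y^{-1}$ satisfies $t\partial_ty\in y\,\mathfrak g[[t]]$ at each $z_j$. So the modification defined by $y$ is fixed by loop rotation. It is a point of $X_{\lambda^*}$ with trivial bundle, a contradiction.

*Step 2: compactification.* Let $\bar C_j$ be a Bott–Samelson resolution of the closure of $C_j$, and put $\bar Z=\prod_j(G\times_B\bar C_j)$. This is a smooth compactification of $Z$ with simple normal crossing boundary. The group $G[[t]]^n$ acts on it and preserves the boundary strata.

The map $\mathcal H_+\to H^1(\mathcal E)$ is always surjective. Hence $Z$ and each boundary stratum map smoothly to $\mathrm{Bun}$. Near any point of $\bar Z$ there are therefore analytic coordinates $(a,b,w)$ such that the boundary is $\prod b_i=0$ and $a\in H^1(\mathcal E)$ is the versal deformation parameter of the bundle.

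At $\mathcal O(\kappa)$, the cocharacter $\kappa$ acts on $H^1(\mathcal E)$ with nonzero weights of one sign. So $D$ has a weighted homogeneous local equation $D_0(a)$, with positive weights.

The $G_1$-invariant frame of $\mathcal D$ on $C_j$ is the extremal Plücker coordinate, which vanishes on the whole boundary of the Schubert variety. Consequently,
$$\rho=u\,|D_0(a)|\prod_i|b_i|^{-m_i},\qquad m_i>0,\tag{3}$$
where $u$ is smooth and positive.

*Step 3: a flow.* Let $\hat Z$ be the real oriented blow-up of $\bar Z$ along its boundary divisors. It is a compact manifold with corners, with interior $Z$. Let $\hat\Theta\subset\hat Z$ be the preimage of $\Theta$. There is a smooth vector field $\xi$ on $\hat Z$ such that:

- $\xi$ points strictly outward along every boundary face;
- locally, $\xi D_0$ is a smooth multiple of $D_0$;
- $\xi\log\rho\ge1$ on $Z\setminus\Theta_Z$.

These conditions are preserved by partitions of unity, so it suffices to construct $\xi$ locally. Near a boundary point, take $-\sum_i\partial/\partial|b_i|$ and use (3). Near an interior point of $\hat\Theta$, take a multiple of the weighted Euler field in $a$. Elsewhere, use Step 1.

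The flow preserves $\hat\Theta$ and its complement, and it exists for all negative times. In particular, $(Z,\Theta_Z)\to(\hat Z,\hat\Theta)$ is a homotopy equivalence of pairs.

Along a forward trajectory off $\hat\Theta$, the function $\rho$ grows at least exponentially. So the trajectory approaches the boundary and exits in finite time. By transversality, the exit time is continuous. Thus
$$\hat Z\setminus\hat\Theta\cong(\partial\hat Z\setminus\hat\Theta)\times[0,\infty),$$
and $H^*(\hat Z,\hat\Theta)=H_c^*(\hat Z\setminus\hat\Theta)=0$. ∎

### 4.3. Proof of (2)⇒(3)

Suppose (3) fails. Let $\iota$ be the open inclusion of the trivial-bundle locus in $\mathrm{Bun}$, and put $\mathcal J=R\iota_*\mathbb Q_\ell$. Since $Z\to\mathrm{Bun}$ is smooth, Verdier duality and Lemma 4.2 give $H_c^*(Z,\mathcal J)=0$. By spreading out and generic base change, the same holds over suitable finite fields $\mathbb F_q$ of arbitrarily large size.

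Let $f(E)$ be the trace of Frobenius on the stalk of $\mathcal J$ at $E$. For the trivial bundle $E_0$ we have $f(E_0)=1$. Let $T_{\nu,z}$ be the Hecke operator of type $\nu$ at $z$, acting on functions on isomorphism classes of bundles. The trace formula, divided by $\prod_j|(P_j/B)(\mathbb F_q)|$, gives
$$(T_{\lambda_1,z_1}\cdots T_{\lambda_n,z_n}f)(E_0)=0.\tag{4}$$

Translations of $\mathbb P^1$ fix every isomorphism class $\mathcal O(\kappa)$. So $T_{\nu,z}=T_\nu$ is independent of $z\in\mathbb F_q$. Write $c_{\lambda_1}*\dots*c_{\lambda_n}=\sum_\nu m^\nu c_\nu$. Then (4) becomes
$$\sum_\nu m^\nu\,(T_\nu f)(E_0)=0.$$

For a single weight $\nu\ne0$, the bundles $E_x$ are isomorphic to $\mathcal O(\nu)$, so they are nontrivial. Hence (4) with $n=1$ gives $(T_\nu f)(E_0)=0$. We can arrange this simultaneously for the finitely many $\nu$ that occur. What remains is $m_\lambda(q)=0$. This holds for arbitrarily large $q$, so the polynomial $m_\lambda$ is zero. ∎

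**Corollary 4.3.** *Let $T\subset H\subset L\subset G$ be connected reductive groups. If $A^H_\mu\ne0$, then $A^L_\mu\neq0$.*

*Proof.* Apply Theorem 4.1 to the simple factors of $H$. It shows that $A^H_\mu\neq0$ if and only if the $H$-bundle defined by some $x\in X^H_\mu$ is trivial. Indeed, besides the conditions on the simple factors, both statements require only that the central part of $\Sigma\mu$ vanish. A trivial $H$-bundle induces a trivial $L$-bundle. ∎

For $H=T$, this is the Parthasarathy–Ranga Rao–Varadarajan theorem in simply laced type. Such transfer statements were studied by Belkale and Kiers [Ki2, Appendix].

## 5. Vanishing forces polynomial solutions

Call a holomorphic $\mathfrak g$-valued one-form $\phi$ on a disc *polynomial* if the connection $d+c\phi$ has a fundamental solution that is polynomial in $c\in\mathbb C$. Write $\omega=\mathcal O(-2)$ for the canonical bundle of $\mathbb P^1$.

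**Proposition 5.1.** *Suppose $A_\lambda=0$ and $E_{x_0}\cong\mathcal O(\theta)$ for some $x_0\in X$. Let $\phi$ span $H^0(\mathcal E_{x_0}\otimes\omega)$. Then $\phi$ is polynomial near every unmarked point $z_0$.*

*Proof.* By Theorem 4.1, all the $E_x$ lie in $\Theta$. So $E_x\cong\mathcal O(\theta)$ for $x$ near $x_0$, and the Kodaira–Spencer map vanishes there. Choose generators $\phi_x$ of $H^0(\mathcal E_x\otimes\omega)$ holomorphically in $x$, with $\phi_{x_0}=\phi$.

Move the $j$-th flag in the direction $a\in\mathfrak g$. The Serre pairing of the resulting Kodaira–Spencer class with $\phi_x$ is $\operatorname{Res}_{z_j}(a,\phi_x)$. Hence all residues of the rational form $\phi_x$ vanish. So $\phi_x=d\psi_x$, where $\psi_x$ is rational and $\psi_x(z_0)=0$. Let $a_j(x)$ be the constant term of $\psi_x$ at $z_j$. Termwise integration in (1) shows that $\psi_x-a_j(x)$ is a local section of $\mathcal E_x$.

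Let $x(u)$ be the integral curve through $x_0$ of the vector field that moves the $j$-th flag by $a_j(x)$. Solve
$$\dot h_j=a_j(x(u))\,h_j,\qquad \dot g=\psi_{x(u)}\,g,\qquad h_j(0)=g(0)=1.$$
Here $g=g(u,z)$ is holomorphic for unmarked $z$. Near $z_j$, the product $h_j^{-1}g$ solves a linear equation in $u$ with coefficient $\operatorname{Ad}(h_j^{-1})(\psi_{x(u)}-a_j)$. This coefficient is a local section of $\mathcal E_{x_0}$. Therefore $g(u,\cdot)$ is an isomorphism $E_{x_0}\to E_{x(u)}$. In particular, it is rational in $z$, with pole orders bounded independently of $u$.

Now
$$\frac{d}{du}(g^{-1}dg)=\operatorname{Ad}(g^{-1})\phi_{x(u)}\in H^0(\mathcal E_{x_0}\otimes\omega)=\mathbb C\phi .$$
So $g^{-1}dg=c(u)\phi$, with $c(0)=0$ and $c'(0)=1$.

Thus, for all small $c$, the solution of $dY=cY\phi$ with $Y(z_0)=1$ lies in a fixed finite-dimensional space of rational matrices. An element of that space is determined linearly by finitely many Taylor coefficients at $z_0$. By the differential equation, those coefficients are polynomials in $c$. So $Y$ is polynomial in $c$. Since $\det Y=1$, the same is true of $Y^{-1}$, which is a fundamental solution of $d+c\phi$. ∎

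The following scaling argument obstructs polynomiality.

**Lemma 5.2.** *Let $\phi$ be polynomial near $0$. After a holomorphic gauge transformation, write $d+c\phi$ as $d+(\Gamma+c\varphi)\,dz$. Suppose $\mathfrak g$ has a rational grading for which $\Gamma$ takes values in degrees $\ge-1$ and $\varphi$ takes values in degrees $\ge m$, where $m\geq 0$. Then $\Gamma_{-1}(0)+\varphi_m(0)$ is nilpotent.*

*Proof.* Normalize the fundamental solution by $Y(0,c)=1$, and let $M$ be its degree in $c$. Let $\eta$ be the grading element. As $\epsilon\to0^+$,
$$\epsilon^{\eta}\,Y(\epsilon z,\epsilon^{-m-1}c)\,\epsilon^{-\eta}\longrightarrow\exp\bigl(-z(\Gamma_{-1}(0)+c\varphi_m(0))\bigr).$$
So $\operatorname{tr}(\Gamma_{-1}(0)+c\varphi_m(0))^k$ has degree at most $M$ in $c$, for every $k$. By the grading, it is a multiple of $c^{k/(m+1)}$. It therefore vanishes for all large $k$. ∎

We combine this with Kostant's theorem on cyclic elements [Ko]:

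> **(K)** If the inner products of a set of roots form an affine Dynkin diagram, then a sum of nonzero vectors, one from each of those root spaces, is not nilpotent.

## 6. Triples of filtrations

From now on $n=3$. A triple of integer filtrations on a vector space $V$ defines a vector bundle $\mathcal V$ on $\mathbb P^1$. It equals $V\otimes\mathcal O$ off the marked points. Near $z_j$ it has a frame $t^{\ell_i}e_i$, where $(e_i)$ is a basis of $V$ adapted to the $j$-th filtration. We call the $\ell_i$ the *exponents* at $z_j$.

Differentiation gives a logarithmic connection
$$d:\mathcal V\to\mathcal V\otimes\omega(z_1+z_2+z_3)\cong\mathcal V(1).$$
Its residues are semisimple, and their eigenvalues are the exponents. Flat subbundles correspond to subspaces of $V$. The triple is GIT-stable exactly when every proper nonzero flat subbundle has smaller slope than $\mathcal V$, and similarly for semistability.

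We write $\operatorname{Hom}$ for flat bundle maps. Codimensions below are taken in the variety of all triples with given exponents.

### 6.1. Cyclic lines

Let $m=\dim V$. A line subbundle $F_1\subset\mathcal V$ is *cyclic* if it lies in no proper flat subbundle. Its derivatives then generate a complete osculating flag $F_\bullet$ of subbundles, with nonzero maps
$$F_i/F_{i-1}\to(F_{i+1}/F_i)(1).$$
Let $k_i(z)$ be the vanishing order of this map at $z$. With $d_i=\deg F_i/F_{i-1}$, we have
$$\sum_zk_i(z)=d_{i+1}-d_i+1.\tag{5}$$
Put $K_i=k_1+\dots+k_{i-1}$. Call $z$ *ramified* if some $k_i(z)>0$.

At a marked point, let $w$ be a local generator of $F_1$. The order of vanishing of linear forms on $w$ defines a complete flag of $V^*$. Choose a basis adapted both to this flag and to the given filtration. In the dual basis,
$$w=\sum_it^{r_i}u_i(t)\,e_i,\qquad \mathcal V=\bigoplus_i\mathcal O\,t^{\ell_i}e_i,$$
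where the $u_i$ are units and $r_1<\dots<r_m$.

The elements $(t\partial_t)^aw$ generate the lattice $\bigoplus\mathcal O\,t^{r_i}e_i$, by a Vandermonde determinant. In a frame $(f_i)$ adapted to $F_\bullet$, induction shows that the same lattice is $\bigoplus\mathcal O\,t^{K_i}f_i$. Comparing elementary divisors, *the numbers $r_i-\ell_i$ are a permutation of the $K_i$.*

Define
$$N_z=\#\{a<b:\ell_a\ge\ell_b\}$$
at a marked point. At an unmarked point, put $N_z=1$ if it is ramified and $N_z=0$ otherwise.

At a marked point, consider the word $(\kappa_1,\dots,\kappa_m)$ with $\kappa_i=r_i-\ell_i$. Since $r_b-r_a\ge b-a$,
$$N_z\le\#\{a<b:\ b-a\le\kappa_b-\kappa_a\}\le\sum_iK_i(z).\tag{6}$$

**Lemma 6.1.** *Fix integers $d$ and $N$.*

*(a) The triples admitting a cyclic line of degree $d$ with $\sum_zN_z\le N$ have codimension at least $\binom{m-1}2-N$.*

*(b) The triples admitting a cyclic line of degree $d$ have codimension at least $1-\chi(\mathcal V(-d))$.*

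*Proof.* (a) There are finitely many choices for the pairs $(r_i,\ell_i)$ and for the number $u$ of unmarked ramified points. Fix them.

The line defines a nondegenerate curve $\mathbb P^1\to\mathbb P(V)$ of fixed degree. Eisenbud and Harris [EH, Theorem 2.3] proved that only finitely many linear series on $\mathbb P^1$ of given degree and dimension have a given Wronskian divisor. So these curves form a family of dimension at most $m^2-1+u$.

Given the curve, the filtration at $z_j$ lies in a Schubert cell of dimension $\#\{a<b:\ell_a>\ell_b\}$. This cell has codimension $\binom m2-N_{z_j}$. The total codimension is therefore at least
$$3\binom m2-(m^2-1)-\sum_zN_z=\binom{m-1}2-\sum_zN_z.$$

(b) By (5) and (6), $\sum_zN_z\le\deg\mathcal V-md+\binom m2$. Apply (a). ∎

### 6.2. Flat flags

The next dimension count is of the kind used by Schofield [S].

**Lemma 6.2.** *Suppose a dense set of triples on $V$ admit a flat flag whose graded pieces $U_1,\dots,U_p$ have fixed exponents and jointly satisfy an isomorphism-invariant condition of codimension at least $c$. Then, for these flags,*
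$$\sum_{a<b}\dim\operatorname{Hom}(U_a,U_b)\ge c.$$
*Suppose $p=2$. Let $i_j$ count the pairs $(\ell,\ell')$ of exponents of $U_1,U_2$ at $z_j$ with $\ell'>\ell$. Then also*
$$\dim U_1\dim U_2-i_1-i_2-i_3\ge c.$$

*Proof.* The pairs consisting of a triple and a flag in the given relative position form a smooth irreducible variety $\mathcal I$. The condition has codimension at least $c$ in $\mathcal I$, and its locus dominates the variety of triples. So the relative dimension of $\mathcal I$ over that variety is at least $c$.

The tangent space to a fibre has dimension at least this relative dimension. It is filtered by subspaces of the $\operatorname{Hom}(U_a,U_b)$ with $a<b$. This proves the first inequality. For $p=2$, the number $i_j$ is the codimension of the $j$-th Schubert condition, so the last expression is the relative dimension. ∎

## 7. Proof of Theorem A

Let $\mathfrak g$ have type $E_6$. Suppose $\lambda$ is a feasible triple with $\Sigma\lambda\in Q$ and $A_\lambda=0$.

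### 7.1. Reduction to two subgroups

No $T$-fixed point $\mu$ is $L$-feasible for a proper Levi subgroup $L\supset T$. Otherwise $\Sigma\mu\in Q\cap\mathbb QQ_L=Q_L$. The simple factors of $L$ have types $A$, $D_4$ or $D_5$, where saturation holds [KT; KKM; Ki1]. So $A^L_\mu\ne0$, and Corollary 4.3 gives $A_\lambda\ne0$.

A non-semisimple reductive subgroup containing $T$ lies in a proper Levi subgroup. By Corollary 4.3, no $\mu$ is feasible for such a subgroup either.

Proposition 3.1 therefore gives a semisimple subgroup $H$ and an $H$-feasible $\mu$ with $\Sigma\mu\notin Q_H$. Its diagram is obtained by deleting one node of $\tilde E_6$. So there are two possibilities:

- $H$ has type $3A_2$, and $\mathfrak g=\mathfrak h\oplus\mathfrak g_1\oplus\mathfrak g_1^*$, where $\mathfrak g_1=V_1\otimes V_2\otimes V_3$ and $\dim V_i=3$.
- $H$ has type $A_1+A_5$, and $\mathfrak g=\mathfrak h\oplus\mathfrak g_1$, where $\mathfrak g_1=S\otimes\Lambda^3V$, $\dim S=2$ and $\dim V=6$.

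A point of $X^H_\mu$ is a triple of filtrations on each of these standard representations, up to shifts. We record:

> **(St)** With the given exponents, no triple on any factor is strictly semistable, and the generic triple is stable.

Indeed, the graded object of a strictly semistable triple would give feasibility for a proper Levi subgroup of $H$.

Choose the shifts so that the exponents are integers and the subbundle of $\mathcal E$ defined by $\mathfrak g_1$ is $\mathcal V_1\otimes\mathcal V_2\otimes\mathcal V_3$, respectively $\mathcal S\otimes\Lambda^3\mathcal V$. The group $Q/Q_H$ has order $3$, respectively $2$, and is generated by any weight of $\mathfrak g_1$. In the first case, after possibly exchanging $\mathfrak g_1$ and $\mathfrak g_1^*$, we have $\deg\mathcal V_i\equiv1\pmod3$. In the second case we may take $\deg\mathcal V=3$ and $\deg\mathcal S=-3$.

Take $x$ generic in $X^H_\mu$. All alternatives considered below are constructible. We may therefore assume that the one which holds at $x$ holds on a dense set.

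Local frames are chosen near a generic point of $\mathbb P^1$, and primes denote derivatives. When applying Lemma 5.2, we write $\mathsf n=\Gamma_{-1}(0)$.

### 7.2. Type $3A_2$

If two consecutive Harder–Narasimhan slopes differ by at least $2$, the subbundle between them is flat and destabilizing. So each $\mathcal V_i$ is a twist of $\mathcal O(1)\oplus\mathcal O^2$.

In that normalization, the line $\mathcal O(1)$ is cyclic. Otherwise it would span a flat subbundle of rank at most $2$, and of degree at least $1$ by (5). This contradicts stability.

It follows that $E_x\cong\mathcal O(\theta)$. Locally, $\phi=s_1\otimes s_2\otimes s_3\,dz$, where $s_i$ spans the cyclic line in $\mathcal V_i$. Use the frames $(s_i,s_i',s_i'')$, with degrees $(1,0,-1)$. Then $\mathsf n$ is a sum of root vectors for the six negative simple roots of $H$, and $\varphi$ is a highest weight vector of $\mathfrak g_1$. These seven roots form $\tilde E_6$. By Lemma 5.2 and (K), $\phi$ is not polynomial. This contradicts Proposition 5.1.

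### 7.3. Type $A_1+A_5$: the bundles

By stability, $\mathcal S=\mathcal O(-1)\oplus\mathcal O(-2)$, and the line $\mathcal O(-1)$ is cyclic. By (5) it is nowhere ramified. So §6.1 gives two facts at each marked point. The two exponents of $S$ are distinct. The order of any nonzero linear form on a local generator of $\mathcal O(-1)$ is one of these exponents.

Next we show that
$$\mathcal V\cong\mathcal O(1)^3\oplus\mathcal O^3.$$
Suppose not. After possibly applying the duality $\mathcal V\mapsto\mathcal V^*(z_1)$, there is a line subbundle of degree at least $2$. Let $U$ be the flat subbundle it spans.

- If $U$ has rank $1,2,3$ or $4$, then (5) gives degree at least $2,3,3$ or $2$ respectively. This contradicts stability.
- If $U$ has rank $6$, then Lemma 6.1(b) gives codimension at least $4$. This contradicts genericity.
- If $U$ has rank $5$ and degree $e\le2$, then Lemma 6.1(b) gives codimension at least $6-e$. Restriction to the cyclic line gives $\dim\operatorname{Hom}(U,V/U)\le2-e$. This contradicts Lemma 6.2.

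Put $\sigma=\mathcal O(1)^3\subset\mathcal V$. Then $E_x\cong\mathcal O(\theta)$, and $\phi$ is a nowhere vanishing section of $\mathcal O(-1)\otimes\Lambda^3\sigma\otimes\omega$. By Proposition 5.1, $\phi$ is polynomial.

On $S$ we always use a frame $(s,s')$ with degrees $(\frac12,-\frac12)$. We will use the following observation twice.

> **(∗)** Let $s(z)\in S$ and $w(z)\in V$ have nonzero Wronskians. Then no nonzero function multiple of $s\otimes(w\wedge w'\wedge w'')\,dz$ is polynomial.

To see this, use the frame $w,w',\dots,w^{(5)}$ with degrees $\frac52,\dots,-\frac52$. The roots occurring in $\mathsf n+\varphi$ form $\tilde E_6$.

The connection induces a map
$$\mathrm{II}:\sigma\to(\mathcal V/\sigma)(1).$$
Both bundles are $\mathcal O(1)^3$, so $\mathrm{II}$ is a constant matrix. It is nonzero by stability. We exclude each possible rank.

### 7.4. Rank three

Use a frame $e_1,e_2,e_3$ of $\sigma$ in degree $\frac12$, together with $e_1',e_2',e_3'$ in degree $-\frac12$. The roots occurring in $\mathsf n+\varphi$ form $\tilde D_4$, with $\varphi$ at the centre. This contradicts Lemma 5.2 and (K).

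### 7.5. Rank one

Put $F_2=\ker\mathrm{II}$ and $F_3=\sigma$, and let $F_4$ be generated by $\sigma$ and its derivatives. These have degrees $2,3,3$, so none is flat. Let $F_1$ be the kernel of $F_2\to(F_3/F_2)(1)$. Let $F_5$ be the subbundle generated by $F_4$ and its derivatives. Then $dF_i\subset F_{i+1}(1)$ for all $i$. Moreover, $\deg F_1\ge0$ and $\deg F_5\ge2$.

If neither $F_1$ nor $F_5$ is flat, then $F_1$ is cyclic, and (∗) gives a contradiction. So by duality we may assume that $F_1$ is flat. Then $\deg F_1=0$ and $\deg F_2/F_1=2$.

Suppose $F_5$ is not flat. Then $F_2/F_1$ is cyclic in $V/F_1$. By Lemma 6.1(b), this has codimension at least $3$. The bundle $F_5/F_1$ contains no nonzero flat subbundle. So $\operatorname{Hom}(F_1,V/F_1)$ injects into $H^0(\mathcal V/F_5)$, which has dimension at most $2$. This contradicts Lemma 6.2.

Suppose $F_5$ is flat. Then the successive quotients of $F_\bullet$ have degrees $(0,2,1,0,-1,1)$. The cyclic line in $F_5/F_1$ again gives codimension at least $3$. By degree, $\operatorname{Hom}(F_1,F_5/F_1)=0$, as one sees by projecting to $F_5/F_4$. Likewise $\operatorname{Hom}(F_5/F_1,V/F_5)=0$, as one sees by restricting to $F_2/F_1$. Finally, $\dim\operatorname{Hom}(F_1,V/F_5)\le1$. This also contradicts Lemma 6.2.

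### 7.6. Rank two

Put $F_1=\ker\mathrm{II}\cong\mathcal O(1)$. Let $F_5$ be generated by $\sigma$ and its derivatives, so that $F_5/\sigma\cong\mathcal O^2$. Neither is flat, and $\mathrm{II}$ induces an isomorphism $\sigma/F_1\to(F_5/\sigma)(1)$.

Let $F_2$ and $F_3$ be the subbundles generated by $F_1$ and its first, respectively first two, derivatives. They have ranks $2$ and $3$, with $F_2\subset\sigma$ and $F_3\ne\sigma$. Let $F_4\supset\sigma$ be the kernel of $F_5\to(\mathcal V/F_5)(1)$.

**Case 1: $F_3\not\subset F_4$.** Let $w$ generate $F_1$. Choose $v\in\sigma\setminus F_1$ with $v'\in F_4$. Use the frame
$$w,\ w',\ w'',\ w''',\ v,\ v'\qquad\text{with degrees}\qquad\tfrac32,\ \tfrac12,\ -\tfrac12,\ -\tfrac32,\ \tfrac12,\ -\tfrac12.$$
Since $v''\in F_5$, the operator $\mathsf n$ has two Jordan chains on $V$, of lengths $4$ and $2$. The element $\varphi$ is a multiple of $s\otimes(w\wedge w'\wedge v)$. The six roots form $\tilde D_5$, contradicting Lemma 5.2 and (K).

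**Case 2: $F_3\subset F_4$, but $dF_3\not\subset F_4(1)$.** Put $w_i=w^{(i)}$ for $0\le i\le4$. The map $F_4/F_2\to(F_5/F_4)(1)$ is nonzero on both $F_3/F_2$ and $\sigma/F_2$. So we can choose $v$ spanning its kernel such that $\sigma=\langle w_0,w_1,w_2+v\rangle$.

Give $w_i$ degree $2-i$, and give $v$ degree $0$. Then
$$\mathsf n:\quad w_0\mapsto w_1\mapsto w_2\mapsto w_3\mapsto w_4\mapsto0,\qquad v\mapsto0,\qquad s\mapsto s'\mapsto0.$$
The element $\varphi$ is a nonzero multiple of $s\otimes\bigl(w_0\wedge w_1\wedge(w_2+v)\bigr)$, of degree $\frac72$.

We show that $\mathsf n+\varphi$ is not nilpotent, using the $27$-dimensional module $(S\otimes V^*)\oplus\Lambda^2V$. Up to nonzero constants, $\varphi$ maps the first summand to the second by contraction, and the second to the first by exterior multiplication. By the grading,
$$\operatorname{tr}(\mathsf n+\varphi)^9=9\sum_{a+b=7}\operatorname{tr}_{S\otimes V^*}(\varphi\,\mathsf n^b\varphi\,\mathsf n^a).\tag{7}$$

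Let $M(z):\sigma\to V/\sigma$ be induced by $e^{z\mathsf n}$. In the bases $(w_0,w_1,w_2+v)$ and $(w_2,w_3,w_4)$,
$$M(z)=\begin{pmatrix}z^2/2&z&0\\ z^3/6&z^2/2&z\\ z^4/24&z^3/6&z^2/2\end{pmatrix}.$$
On $S\otimes V^*$, the operator $\varphi e^{y\mathsf n}\varphi e^{z\mathsf n}$ has image in $s\otimes(V/\sigma)^*$. Up to a nonzero constant, it acts there by $f\mapsto z\,f\circ M(-z)\operatorname{adj}M(y)$. Its trace is therefore a nonzero multiple of
$$z\operatorname{tr}\bigl(M(-z)\operatorname{adj}M(y)\bigr)=\frac{z^2y^2(y+z)^2(2y+z)}{24}.$$
The coefficients of this polynomial are nonnegative. Up to the same constant, the sum in (7) adds them with the positive weights $a!\,b!$. So (7) is nonzero, contradicting Lemma 5.2.

**The remaining cases.** We may now assume $dF_i\subset F_{i+1}(1)$ for all $i$. Put $\delta=\deg F_2/F_1$. Then $\delta\in\{0,1\}$.

The map $\mathrm{II}$ is nowhere zero on $F_2/F_1$. So $F_3/F_2$ has degree $\delta-1$, and
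$$F_4/F_2=(F_3/F_2)\oplus(\sigma/F_2)\tag{8}$$
at every point. The successive quotients of $F_\bullet$ thus have degrees
$$(1,\ \delta,\ \delta-1,\ 2-\delta,\ 1-\delta,\ 0).\tag{9}$$

**Case 3: $U=F_3$ is flat.** Stability gives $\delta=0$. Both $U$ and $V/U$ have nowhere ramified cyclic lines, with degree sequences $(1,0,-1)$ and $(2,1,0)$. By Lemma 6.1(b), each condition has codimension at least $1$. Lemma 6.2 gives
$$\dim\operatorname{Hom}(U,V/U)\ge2,\qquad i_1+i_2+i_3\le7.$$

A flat map $U\to V/U$ is determined by its restriction to $F_1$. By degree, that restriction lands in $F_5/U$, and its projection to $F_5/F_4\cong\mathcal O(1)$ is a scalar. So some nonzero flat map sends $F_1\cong\mathcal O(1)$ into $F_4/U\cong\mathcal O(2)$.

Both lines are cyclic, so this map is an isomorphism of vector spaces. The single zero of $F_1\to F_4/U$ must therefore be a marked point, say $z_1$. Both bundles are generated by the derivatives of their cyclic lines. Hence the exponents of $V/U$ equal those of $U$ at $z_2$ and $z_3$, and are smaller by one at $z_1$.

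The exponents of $U$ at each marked point are distinct. So $i_2=i_3=3$, and therefore $i_1\le1$. This forces the exponents of $U$ at $z_1$ to be consecutive.

The Wronskian of the plane curve defined by $F_1$ thus vanishes only at $z_2$ and $z_3$. By Eisenbud–Harris finiteness, its linear series is invariant under the torus fixing those two points. So the series is spanned by monomials, and its exponents at $z_2$ and $z_3$ are opposite up to a shift. Up to shifts, the exponents of $V$ are therefore
$$(0,1,1,2,2,3),\qquad(a,a,b,b,c,c),\qquad(-a,-a,-b,-b,-c,-c),$$
for some integers $a<b<c$.

Consider three generic triples of rank two, with exponents
$$\{0,3\},\{a,c\},\{-a,-c\};\qquad\{1,2\},\{a,b\},\{-a,-b\};\qquad\{1,2\},\{b,c\},\{-b,-c\}.$$
They have equal degrees. They are semistable because the three gaps in each satisfy the triangle inequalities. Their direct sum is strictly semistable, contradicting (St).

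**Case 4: $F_3$ is not flat.** Now $F_1$ is cyclic, with osculating flag $F_\bullet$. We first extract one more consequence of polynomiality.

*Claim. At a marked point with $k_3=1$, the residue $R$ on $\mathcal V$ satisfies $\operatorname{tr}(R|F_3)\ne\frac12\operatorname{tr}R$.*

*Proof of the claim.* Let $\psi_1$ and $\sigma_1$ be local generators of $\Lambda^3F_3$ and $\Lambda^3\sigma$. By (8),
$$d\psi_1=\alpha\psi_1+\beta\sigma_1,$$
where $\alpha,\beta$ are logarithmic forms and $\beta$ vanishes to order $k_3$ as a logarithmic form. Near a generic point, put $\psi=e^{-\int\alpha}\psi_1$. Then $d\psi$ is a nonzero multiple of $\sigma_1$. So $\phi=s\otimes d\psi$ for a local section $s$ of $\mathcal O(-1)\subset\mathcal S$.

Put $\Psi=s\otimes\psi$. In an adapted frame, $\Psi$, $s\otimes\sigma_1$ and $s'\otimes\psi$ are root vectors. The first root has inner product $1$ with each of the others. So $\Psi$ is nilpotent and commutes with both $\phi$ and $d\Psi$. Consequently,
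$$e^{c\Psi}(d+c\phi)e^{-c\Psi}=d-c\,ds\otimes\psi.$$
Thus $ds\otimes\psi$ is polynomial.

By (∗), $s'$ must lie in a fixed line of $S$. Since $s$ itself does not, there is $f\in S^*$ with $f(s)=1$. Therefore
$$d\psi=(f\otimes1)\phi.$$

Continue this identity to a marked point with $k_3=1$. The left side is $t^{-\operatorname{tr}(R|F_3)}\sigma_1\,dt$ times a unit. The right side is $f(s_1)\sigma_1\,dt$, where $s_1$ is a local generator of $\mathcal O(-1)$. By §7.3, the number $-\operatorname{tr}(R|F_3)$ is an exponent of $S$. The two exponents of $S$ are distinct. Their mean is $-\frac12\operatorname{tr}R$, because the exponents of $\mathfrak g_1$ sum to zero. This proves the claim.

We now bound $\sum_zN_z$. By (5) and (9), $k_2=k_4=0$ everywhere, and
$$\sum_z(k_1,k_3,k_5)(z)=(0,4,0)\quad\text{or}\quad(1,2,1).$$
Up to duality, which exchanges $k_1$ and $k_5$, the possible ramified points and their bounds are:

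| $(k_1,k_3,k_5)$ | letters $K_i$ | bound on $N_z$ |
|---|---|---|
| $(0,1,0)$ | 000111 | 2 |
| $(0,2,0)$ | 000222 | 4 |
| $(0,3,0)$ | 000333 | 7 |
| $(0,4,0)$ | 000444 | 9 |
| $(1,0,0)$ | 011111 | 1 |
| $(1,1,0)$ | 011222 | 4 |
| $(1,2,0)$ | 011333 | 7 |
| $(1,0,1)$ | 011112 | 3 |
| $(1,1,1)$ | 011223 | 7 |
| $(1,2,1)$ | 011334 | 9 |

At unmarked points the bounds are trivial. At marked points we count the pairs in (6), for an arbitrary ordering of the letters. A letter $\kappa$ begins at most $\max K-\kappa$ pairs.

- **Row $(0,1,0)$.** If $N_z=3$, the exponents form three equal pairs. The residue is cyclic on $F_3$ and on $\mathcal V/F_3$, so it has simple spectrum on each. The two spectra would then coincide, contradicting the claim.
- **Rows $(0,2,0)$, $(0,3,0)$, $(0,4,0)$.** At most one $0$ is immediately followed by $22$, respectively by $333$. This gives $2+1+1$ and $3+2+2$. The last bound is $3\cdot3$.
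- **Rows $(1,0,0)$, $(1,1,0)$, $(1,2,0)$.** Sum $\max K-\kappa$ over the letters.
- **Rows $(1,0,1)$, $(1,1,1)$, $(1,2,1)$.** At most $2\max K-1$ pairs involve the smallest or the largest letter. The four middle letters contribute at most $0$, $2$ and $3$ pairs respectively. This gives $3$, $7$ and $10$. To reach $10$, exactly three letters would have to lie between $0$ and $4$, while $1133$ would have to occur as a consecutive block. These two requirements are incompatible.

For the total $(0,4,0)$, the five partitions of $4$ give the bounds $9,9,8,8,8$.

For the total $(1,2,1)$, suppose first that one point has $k_3=2$. Then the sum is at most $\max(9,\,7+1,\,4+3)$. If instead two points have $k_3=1$, the sum is at most $\max(7+2,\,4+4,\,4+2+1,\,2+2+3)$.

In every case,
$$\sum_zN_z\le9<\binom52 .$$
By Lemma 6.1(a), such triples have positive codimension. This contradicts the genericity of $x$.

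All cases are excluded, and Theorem A is proved. ∎
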